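# Equilibrium states obtained from specification are Bernoulli up to a period

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the unique equilibrium states in the theorems of Bowen, Franco, Climenhaga–Thompson and Pacifico–Yang–Yang are Bernoulli up to a period. This holds for homeomorphisms and flows on arbitrary compact metric spaces, with no hypotheses beyond those of the uniqueness theorems. It follows from a general criterion requiring only almost expansivity and an upper bound on partition sums at one scale. As an application, the Bowen–Margulis measure of a compact, geodesically complete, rank one, locally CAT(0) space is Bernoulli, except for trees with all edge lengths in some $c\mathbb Z$.

## 1. Introduction

### The problem and previous results

Bowen [Bo] proved that an expansive homeomorphism with specification has a unique equilibrium state for each potential with bounded distortion. Franco [Fr] treated flows. Climenhaga and Thompson [CT] replaced all three hypotheses by non-uniform versions at fixed scales, and Pacifico, Yang and Yang [PYY] weakened the specification hypothesis further. These theorems are purely topological. We ask whether the measures they produce are Bernoulli.

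The strongest conclusion I know of in this generality is the K-property. Ledrappier [Le] proved it in Bowen's setting. Call and Thompson [CaT] and Call [Ca] proved it for special decompositions, assuming a pressure gap for the product system. Wang [Wa] has recently obtained further K-property theorems for flows and homeomorphisms with non-uniform structure.

The Bernoulli property has been proved in the presence of additional structure.

- **Markov codings** give it, up to a period, for shift spaces with non-uniform specification [Cl1], smooth non-uniformly hyperbolic systems [LLS, ALP, LL], and CAT(−1) geodesic flows [CLT].
- **Stable and unstable geometry**, through the Ornstein–Weiss argument [OW], gives it for the measure of maximal entropy of rank one manifolds [CaT], for certain manifolds without conjugate points [Wu], and for flat surfaces with cone points [CCESW].

A recent preprint of Austin [Au2] relates Bernoullicity of unique equilibrium measures to differentiability of the pressure. I have not seen the full texts of [Au2] or [Wa], so the comparison with these two preprints is provisional. Neither is used below.

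Our starting point is the idea of Call, Constantine, Erchenko, Sawyer and Work [CCESW], which builds on [Cl2]: Gibbs-type estimates force a product structure between past and future, and this upgrades K to Bernoulli. Their argument uses brackets of stable and unstable sets, which do not exist in our setting. We replace local product structure by a bound on the mutual information between past and future, inequality (1) below. We replace the Ornstein–Weiss argument by a coupling argument.

### Results

Let $(f_t)_{t\in\mathbb T}$, with $\mathbb T=\mathbb Z$ or $\mathbb R$, act continuously on a compact metric space $(X,d)$. Let $d_t(x,y)$ be the maximum of $d(f_ux,f_uy)$ over $u\in[0,t]$ for flows, and over $u\in\{0,\dots,t-1\}$ for maps. Let $S_t\varphi$ be the corresponding integral or sum of a continuous function $\varphi$, and let $P$ be the pressure of $\varphi$. Put
$$d_\infty(x,y)=\sup_{u\in\mathbb T}d(f_ux,f_uy),\qquad \Gamma_\varepsilon=\{(x,y):d_\infty(x,y)\le\varepsilon\},$$
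and $\Gamma_\varepsilon(x)=\{y:(x,y)\in\Gamma_\varepsilon\}$.

Let $\mu$ be an invariant probability measure and $h=h_\mu(f_1)$. Let $H_t(\varepsilon)$ be the infimum of $H_\mu(Z)$ over finite Borel partitions $Z$ whose atoms have $d_t$-diameter at most $\varepsilon$. We use two conditions.

**(E)** For $\mu$-a.e. $x$, the set $\Gamma_\varepsilon(x)$ is totally bounded in the metric $d_\infty$.

**(B)** $\liminf_{t\to\infty}\,(H_t(\varepsilon)-th)<\infty$.

**Theorem A.** *Let $\mu$ be a weakly mixing measure of finite entropy for a homeomorphism. If (E) and (B) hold for some $\varepsilon>0$, then $\mu$ is Bernoulli.*

For shift spaces with $\varepsilon$ small, this is classical (see [Br]).

Call $\mu$ *almost expansive at scale $\varepsilon$* if, for a.e. $x$, the set $\Gamma_\varepsilon(x)$ lies in a bounded segment of the orbit of $x$. This implies (E), and for ergodic $\mu$ it implies $h<\infty$ [CT, §3].

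Call $\mu$ *Bernoulli up to a period* if the system is isomorphic to a Bernoulli shift or flow, or to the product of one with the rotation on $\mathbb T/c\mathbb Z$ for some positive $c\in\mathbb T$. The one-point system counts as Bernoulli. Such a measure is Bernoulli exactly when it is weakly mixing.

Finally, let $\Lambda_t(\varepsilon)$ be the infimum of $\sum_{U\in\mathcal U}\exp(\sup_U S_t\varphi)$ over finite covers $\mathcal U$ of $X$ by sets of $d_t$-diameter at most $\varepsilon$.

**Theorem B.** *Let $\mu$ be an ergodic measure for a homeomorphism or flow, almost expansive at scale $\varepsilon$. If (B) holds, then $\mu$ is Bernoulli up to a period. Condition (B) holds whenever $\mu$ is an equilibrium state for $\varphi$ and $\liminf_{t\to\infty} e^{-tP}\Lambda_t(\varepsilon)<\infty$.*

We recall the framework of [CT]. A pair $(x,t)$ denotes an orbit segment. A *decomposition* of a collection $\mathcal D$ of segments writes, for each $(x,t)\in\mathcal D$, the length as $t=p+g+s$ with
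$$(x,p)\in\mathcal P,\qquad (f_px,g)\in\mathcal G,\qquad (f_{p+g}x,s)\in\mathcal S.$$
For flows, $[\mathcal C]$ consists of the pairs $(x,n)$, $n\in\mathbb N$, such that $(f_{-u}x,n+u+v)\in\mathcal C$ for some $u,v\in[0,1]$. For maps, $[\mathcal C]=\mathcal C$. Write $\mathcal C_t=\{x:(x,t)\in\mathcal C\}$ and
$$\Lambda(\mathcal C,\delta,\varepsilon,t)=\sup_E\sum_{x\in E}\exp\Big(\sup_{d_t(x,y)<\varepsilon}S_t\varphi(y)\Big).$$
Here $E\subset\mathcal C_t$ ranges over $(t,\delta)$-separated sets, meaning that distinct points have $d_t>\delta$.

**Theorem C.** *Let $\varepsilon\ge10\delta>0$. Suppose $\mathcal D$ has a decomposition with the following properties.*

1. *There are $\tau,t_0$ such that, for all $(x_1,t_1),\dots,(x_k,t_k)\in\mathcal G$ with $t_j\ge t_0$, there are a point $y$ and times $a_1=0,a_2,\dots,a_k$ with $a_{j+1}-a_j-t_j\in[0,\tau]$ and $d_{t_j}(f_{a_j}y,x_j)<\delta$.*
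2. *$|S_t\varphi(x)-S_t\varphi(y)|$ is uniformly bounded over $(x,t)\in\mathcal G$ and $d_t(x,y)<\varepsilon$.*
3. *$\limsup_{t\to\infty}\frac1t\log\Lambda(\mathcal D^c\cup[\mathcal P]\cup[\mathcal S],\delta,\varepsilon,t)<P$.*

*Then every ergodic equilibrium state that is almost expansive at scale $\varepsilon$ is Bernoulli up to a period.*

These hypotheses are implied by those of [CT, Theorems A, 2.9 and 5.6] and of [PYY, Theorem A]. So the unique equilibrium states in all those theorems are Bernoulli up to a period. The period cannot be removed, as periodic subshifts of finite type and constant suspensions show.

**Corollary D.**

1. *The equilibrium state in Bowen's theorem is Bernoulli.*
2. *Let a non-elementary group act freely, properly and cocompactly by isometries on a proper, geodesically complete CAT(0) space $Y$ with a rank one axis. The measure of maximal entropy of the quotient geodesic flow is Bernoulli, unless $Y$ is a tree with all edge lengths in some $c\mathbb Z$.*
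3. *For every closed manifold without conjugate points in the class $\mathcal H$ of [CKW], the measure of maximal entropy of the geodesic flow is Bernoulli.*

In (2), Ricks [Ri1, Ri2] proved mixing and uniqueness. In (3), [CKW] proves mixing, and Bernoullicity in dimension two; this part overlaps with [Wu]. We do not treat noncompact spaces or specification with unbounded gaps.

## 2. Results used

We write $I$ for mutual information and $\mathrm{KL}$ for relative entropy, with natural logarithms. For measures on words of the same length, $\bar d$ is the least expected proportion of mismatches over all couplings. Besides basic entropy theory, we use the following.

**(T1) Ornstein theory [Or].** A stationary finite-valued process $w$ is Bernoulli if it is very weak Bernoulli, that is, if
$$\mathbb E\,\bar d\big(\mathrm{law}(w_{[0,N)}\mid w_{(-\infty,0)}),\ \mathrm{law}(w_{[0,N)})\big)\to0.$$
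Factors and increasing limits of Bernoulli systems are Bernoulli. A flow is Bernoulli if one of its nonzero time maps is. For positive $c\in\mathbb T$, every Bernoulli shift of finite entropy is the time-$c$ map of a Bernoulli $\mathbb T$-action.

**(T2) The weak Pinsker theorem [Au1].** For every $\eta>0$, an ergodic system of finite positive entropy is isomorphic to the product of an i.i.d. process and a process of entropy less than $\eta$. By the theorems of Ornstein and Krieger, both can be taken finite-valued.

**(T3) Ledrappier–Walters [LW].** For a continuous factor map of compact metric systems, the entropy of an invariant measure is at most the entropy of its image plus the average topological entropy of the fibers.

**(T4) Berg [Be].** A self-joining of a K-system of finite entropy $h$ is the product joining if it has entropy $2h$.

**(T5) Marton [Ma] and Bretagnolle–Huber [BH].** For probability measures on finite sets,
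$$\bar d(\nu,\pi^{\otimes N})\le\sqrt{\mathrm{KL}(\nu\|\pi^{\otimes N})/(2N)},\qquad \sum_z\min\{q'(z),q(z)\}\ge\tfrac12e^{-\mathrm{KL}(q'\|q)}.$$

Also, if couplings of $\mu$ with itself converge weakly, then they converge on every Borel rectangle. This follows by approximating indicators in $L^1(\mu)$ by continuous functions.

## 3. Product structure and the K-property

In this section $T$ is a homeomorphism and $\mu$ is an invariant measure, not necessarily ergodic, that satisfies (E) and has $h<\infty$.

**Lemma 1.** *(a) Every self-joining of $\mu$ concentrated on $\Gamma_\varepsilon$ has entropy at most $h$.*

*(b) If the atoms of a finite partition $Z$ have $d_n$-diameter at most $\varepsilon$, then $h_\mu(T^n,Z)=nh$.*

*Proof.* (a) Apply (T3) to the first projection $\Gamma_\varepsilon\to X$. By (E), almost every fiber has zero topological entropy.

(b) Take the relatively independent self-joining of $(X,\mu,T^n)$ over the factor generated by $Z$. It is concentrated on $\Gamma_\varepsilon$ and has entropy $2nh-h_\mu(T^n,Z)$. By the argument of (a), applied to $T^n$, this is at most $nh$. ∎

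Now assume (B). There are a constant $C$ and, for infinitely many $n$, a partition $Z$ of $d_n$-diameter at most $\varepsilon$ with $H_\mu(Z)\le nh+C$. Put $Z_j(x)=Z(T^{jn}x)$. If $\mathcal F$ is an invariant $\sigma$-algebra on which $T$ has entropy $h(\mathcal F)$, Lemma 1(b) gives
$$H(Z_j\mid Z_0,\dots,Z_{j-1},\mathcal F)\ge h_\mu(T^n,Z\mid\mathcal F)\ge nh-nh(\mathcal F).$$
Therefore
$$I(Z_j\,;\,Z_0,\dots,Z_{j-1},\mathcal F)\le C+nh(\mathcal F)\qquad(j\ge0).\tag{1}$$
This is our substitute for local product structure.

The next lemma passes from the scale $\varepsilon$ to all smaller scales.

**Lemma 2.** *Let $\theta_n$ be random measures on $X$ of mass at most 1, with $\mathbb E\theta_n\le\mu$ and $\mathbb E\theta_n(X)\ge a>0$. Suppose $\mathbb E[\theta_n\otimes\theta_n]$ converges weakly to a measure $\lambda$ concentrated on $\Gamma_\varepsilon$. Then $\lambda(\Gamma_\delta)>0$ for every $\delta>0$.*

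*Proof.* By compactness, we may assume that $\theta_n$ converges in law to a random measure $\theta$. Then $\mathbb E\theta\le\mu$, $\mathbb E\theta(X)\ge a$ and $\lambda=\mathbb E[\theta\otimes\theta]$.

Almost surely, $\theta\otimes\theta$ is concentrated on $\Gamma_\varepsilon$, and $\theta$ gives no mass to the exceptional set in (E). If also $\theta\ne0$, Fubini's theorem gives a point $x$ such that $\theta$ is concentrated on $\Gamma_\varepsilon(x)$ and this set is totally bounded for $d_\infty$. Cover it by finitely many closed sets $\Gamma_{\delta/2}(y)$. One of them has positive $\theta$-measure, so $(\theta\otimes\theta)(\Gamma_\delta)>0$. Since $\theta\neq0$ with positive probability, the lemma follows. ∎

Let $\Pi$ be the Pinsker $\sigma$-algebra of $(X,\mu,T)$.

**Lemma 3.** *Assume (B). There is a self-joining $\lambda$ of $\mu$, concentrated on $\Gamma_\varepsilon$, such that $\lambda(\Gamma_\delta)>0$ for all $\delta>0$ and $\lambda\ll\mu\otimes\mu$ on $\Pi\otimes\Pi$. If $\mu$ is weakly mixing, then it is K.*

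*Proof.* Choose an atom of $Z$ according to $\mu$, and choose $x,x'$ independently from $\mu$ conditioned on that atom. Let $k$ be independent and uniform in $[0,n)$. Let $\lambda_n$ be the law of $(T^kx,T^kx')$, and let $\lambda$ be a weak limit of these measures. It is a self-joining.

For fixed $r$, with probability at least $1-2r/n$ we have $d(T^{k+l}x,T^{k+l}x')\le\varepsilon$ for all $|l|\le r$. Hence $\lambda$ is concentrated on $\Gamma_\varepsilon$. Apply Lemma 2 with $\theta_n$ the law of $T^kx$ given $k$ and the atom. It gives $\lambda(\Gamma_\delta)>0$.

Let $Q$ be a finite $\Pi$-measurable partition. For each fixed $k$, data processing and (1) with $j=0$ give
$$I\big(Q(T^kx);Q(T^kx')\big)\le I(Z;\Pi)\le C.$$
By convexity, $\mathrm{KL}(\lambda_n\|\mu\otimes\mu)\le C$ on the partition $Q\times Q$. This bound passes to $\lambda$. Taking the supremum over $Q$ bounds the relative entropy on $\Pi\otimes\Pi$, which proves absolute continuity.

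Suppose $\mu$ is weakly mixing. The measure $\lambda^\delta=\lambda(\cdot\mid\Gamma_\delta)$ is invariant. Its marginals are absolutely continuous with respect to $\mu$, so they equal $\mu$ by ergodicity. Similarly, $\lambda^\delta=\mu\otimes\mu$ on $\Pi\otimes\Pi$, since $\mu\otimes\mu$ is ergodic. As $\delta\to0$, the measure $\lambda^\delta$ tends to the diagonal joining. Thus, for $B\in\Pi$,
$$\mu(B)^2=\lambda^\delta(B\times B)\to\mu(B).$$
So $\Pi$ is trivial. ∎

## 4. A number measuring the failure of Bernoullicity

Let $A$ be a finite alphabet. For $v\in A^L$, let $e(v)$ be the invariant probability measure on the periodic shift orbit generated by $v$. For a probability measure $\nu$ on $A^L$, put $e(\nu)=\int e(v)\,d\nu(v)$.

Write $H^{(r)}(\beta)$ for the entropy of the $r$-block marginal of an invariant measure $\beta$. Shearer's inequality for the $L$ cyclic intervals of length $r$, followed by concavity of entropy, gives
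$$\frac{H(\nu)}L\le \frac{H^{(r)}(e(\nu))}r\qquad(L\ge r).\tag{2}$$

Fix an ergodic measure $\rho$ on $A^{\mathbb Z}$, and a metric $\mathrm{dist}$ for the weak topology. Define
$$\Delta(\nu)=\frac1L+\mathrm{dist}(e(\nu),\rho)+\Big|\frac{H(\nu)}L-h(\rho)\Big|$$
and
$$D=\lim_{\kappa\downarrow0}\ \sup\{\bar d(\nu,\nu'):\Delta(\nu),\Delta(\nu')\le\kappa\},$$
where $\nu,\nu'$ are measures on words of a common length. This quantifies Ornstein's notion of a finitely determined process.

**Lemma 4.** *Consider a sequence of integers $N\to\infty$. For each term, let $W$ be a random variable and $v$ a random word whose length $L\le N$ is a function of $W$. Let $\nu_W=\mathrm{law}(v\mid W)$. Suppose that*
$$\mathbb E\big[\tfrac LN e(v)\big]\to c\beta,$$
*where $c\in[0,1]$ and $\beta$ is an invariant probability measure. Empty words contribute zero.*

*(a) $H(v\mid W)\le(c\,h(\beta)+o(1))N$.*

*(b) If $\beta=\rho$ and $H(v\mid W)\ge(c\,h(\rho)-o(1))N$, then $\mathbb E\big[\frac LN\mathbf 1\{\Delta(\nu_W)>\kappa\}\big]\to0$ for every $\kappa>0$.*

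*Proof.* We have $\mathbb EL/N\to c$, so both claims are trivial if $c=0$. Otherwise, let $\mathbb P^*$ be the probability with density $L/\mathbb EL$. Then $L\to\infty$ in $\mathbb P^*$-probability, $\mathbb E^*e(\nu_W)\to\beta$, and
$$H(v\mid W)/\mathbb EL=\mathbb E^*[H(\nu_W)/L].$$
By (2) and concavity, the upper limit of this quantity is at most $H^{(r)}(\beta)/r$ for every $r$. This proves (a).

In (b), $\rho$ is an extreme point of the set of invariant measures. Hence $e(\nu_W)\to\rho$ in $\mathbb P^*$-probability. By (2), the positive part of the bounded variable $H(\nu_W)/L-h(\rho)$ tends to zero in probability. Its mean is at least $-o(1)$, so its negative part also tends to zero. ∎

**Lemma 5.** *If $D=0$, then $\rho$ is Bernoulli.*

*Proof.* Let $w$ have law $\rho$. Apply Lemma 4(b) to $v=w_{[0,N)}$, once with $W=w_{(-\infty,0)}$ and once with $W$ trivial. In both cases $H(v\mid W)\ge Nh(\rho)$. Since $D=0$, we obtain the very weak Bernoulli condition of (T1). ∎

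The definition of $D$ allows arbitrary pairs of measures. We next show that, for a K-process, independently chosen conditional measures are already at distance at least $D$.

**Proposition 6.** *Suppose $\rho$ is K. Suppose the process $w\sim\rho$ is isomorphic to a pair $(b,\xi)$ of independent finite-valued processes, with $b$ i.i.d. Let $\rho^m_\xi$ be the law of $w_{[0,m)}$ given the whole sequence $\xi$. If $\xi'$ is an independent copy of $\xi$, then*
$$D\le\liminf_{m\to\infty}\mathbb E\,\bar d(\rho^m_\xi,\rho^m_{\xi'}).$$

*Proof.* Let $\pi$ be the law of $b_0$, taken to have full support. Then $h(\rho)=H(\pi)+h(\xi)$. Fix $\gamma>0$ and a sliding block code $\Psi$ of radius $r$ such that
$$\mathbb P(\Psi(b,\xi)_0\ne w_0)\le\gamma.$$
We apply block codes to finite words cyclically. Take a sequence of pairs $\nu,\nu'$ on $A^N$ with $\Delta(\nu),\Delta(\nu')\to0$ and $\bar d(\nu,\nu')\to D$.

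*Step 1: splitting $\nu$.* Let $u\sim\nu$. Approximate the map $w\mapsto(b,\xi)$ by sliding block codes, and apply these codes to $u$. Call the resulting words $(\tilde b,\tilde\xi)$. If the approximation improves slowly enough along the sequence, then
$$\mathbb E\,e(u,\tilde b,\tilde\xi)\to\mathrm{law}(w,b,\xi).$$
In particular, $u$ and $\Psi(\tilde b,\tilde\xi)$ differ in an expected proportion at most $\gamma+o(1)$ of positions. The same holds for codes with arbitrarily small error, so Fano's inequality gives $H(u\mid\tilde b,\tilde\xi)=o(N)$. Hence
$$H(\tilde b,\tilde\xi)\ge(h(\rho)-o(1))N.$$

Lemma 4(a) gives $H(\tilde b)\le(H(\pi)+o(1))N$ and $H(\tilde\xi)\le(h(\xi)+o(1))N$. It follows that
$$H(\tilde\xi)=(h(\xi)+o(1))N,\qquad H(\tilde b\mid\tilde\xi)=(H(\pi)+o(1))N.\tag{3}$$
Consequently
$$\mathbb E\,\mathrm{KL}\big(\mathrm{law}(\tilde b\mid\tilde\xi)\,\|\,\pi^{\otimes N}\big)=-H(\tilde b\mid\tilde\xi)-\sum_{k<N}\mathbb E\log\pi(\tilde b_k)=o(N).$$
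By Marton's inequality, changing $o(N)$ letters of $\tilde b$ on average produces a word $\hat b\sim\pi^{\otimes N}$ independent of $\tilde\xi$. Thus
$$\bar d\big(\nu,\mathrm{law}\,\Psi(\hat b,\tilde\xi)\big)\le\gamma+o(1).\tag{4}$$
The same construction for $\nu'$ gives $\hat b'$ and $\tilde\xi'$.

*Step 2: coupling the $\xi$-parts.* Take $\tilde\xi$ and $\tilde\xi'$ independent. By (3) and Lemma 4(a), every limit of $\mathbb E\,e(\tilde\xi,\tilde\xi')$ is a self-joining of $\xi$ with entropy $2h(\xi)$. The process $\xi$ is K, being a factor of $w$. So (T4) gives
$$\mathbb E\,e(\tilde\xi,\tilde\xi')\to\mathrm{law}(\xi)\otimes\mathrm{law}(\xi).\tag{5}$$

*Step 3: coupling the i.i.d. parts.* Fix $m>2r$. For words $\sigma,\sigma'$ of length $m$ in the alphabet of $\xi$, put
$$c_m(\sigma,\sigma')=\min\ \frac1m\,\mathbb E\,\#\{k\in[r,m-r):\Psi(a,\sigma)_k\ne\Psi(a',\sigma')_k\}.$$
The minimum is over couplings $(a,a')$ of $\pi^{\otimes m}$ with itself.

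Cut $\mathbb Z/N\mathbb Z$ into $\lfloor N/m\rfloor$ consecutive intervals of length $m$ and a remainder. Given $(\tilde\xi,\tilde\xi')$, couple $\hat b$ and $\hat b'$ by the minimizing couplings, independently on the different intervals. On the remainder use independent letters. Each of $\hat b,\hat b'$ is then i.i.d. and independent of $(\tilde\xi,\tilde\xi')$, so (4) applies. Averaging over the position of the first cut and using (5), we obtain
$$D\le2\gamma+\frac{2r}m+\mathbb E\,c_m(\xi_{[0,m)},\xi'_{[0,m)}).$$

Given $\xi$, the word $w_{[0,m)}$ is a function of the i.i.d. sequence $b$. An optimal coupling of $\rho^m_\xi$ and $\rho^m_{\xi'}$ therefore lifts to a coupling of two i.i.d. sequences. Using this coupling in the definition of $c_m$ gives
$$\mathbb E\,c_m(\xi_{[0,m)},\xi'_{[0,m)})\le2\gamma+\mathbb E\,\bar d(\rho^m_\xi,\rho^m_{\xi'}).$$
Let $m\to\infty$ and then $\gamma\to0$. ∎

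## 5. Proof of Theorem A

By Lemma 3, $\mu$ is K. If $h=0$ the system is trivial, so assume $h>0$.

Let $\alpha$ be a finite partition of diameter at most $\varepsilon$ whose atoms have $\mu$-null boundaries. Let $w(x)$ be the $\alpha$-name of $x$, and let $\rho$ be its law. Then $\rho$ is K, and $h(\rho)=h$ by Lemma 1(b). There is a refining sequence of such partitions with diameters tending to zero. By Lemma 5 and (T1), it suffices to prove that $D=0$ for $\rho$.

We construct a coupling that aligns two orbits for a positive fraction of the time, and then recouple the remaining times at cost at most $D$. This is in the spirit of Rudolph's nesting argument for isometric extensions [Ru].

Let $n\to\infty$ through the values for which the partition $Z$ of Section 3 exists. For each $n$, use (T2) to split $w$ as $(b,\xi)$ with $h(\xi)\le1/n$, and regard $\xi$ as a function of $x$. By Proposition 6, we can choose a multiple $N=Mn$ of $n$ with
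$$\mathbb E\,\bar d(\rho^N_\xi,\rho^N_{\xi'})\ge D-1/n.\tag{6}$$
We pass to subsequences freely.

**Step 1: coupling through an i.i.d. sequence.** Let $q$ be the law of $Z_0$, and let $q_j$ be the conditional law of $Z_j$ given $\xi,Z_0,\dots,Z_{j-1}$. By (1), $\mathbb E\,\mathrm{KL}(q_j\|q)\le C+1$. By (T5) and Jensen's inequality,
$$\mathbb E\sum_z\min\{q_j(z),q(z)\}\ge a:=\tfrac12e^{-C-1}.$$

Sample $\xi$. For $j=0,\dots,M-1$, given all previous choices, sample $(Z_j,Y_j)$ from a maximal coupling of $q_j$ and $q$. Finally, sample $x$ from $\mu$ conditioned on $\xi,Z_0,\dots,Z_{M-1}$. Then:

- $x$ has law $\mu$;
- $Y=(Y_j)$ is i.i.d. and independent of $\xi=\xi(x)$;
- $\mathbb P(Z_j(x)=Y_j)\ge a$ for every $j$.

Let $x'$ be a conditionally independent copy of $x$ given $Y$, and put $\xi'=\xi(x')$. The conditional law of $\xi'$ given $(x,Y)$ equals its law given $Y$, which is its unconditional law. So $\xi'$ is independent of $x$. Symmetrically, $\xi$ is independent of $x'$.

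Put $w=w(x)$ and $w'=w(x')$. We have shown that $\xi,\xi'$ are independent and that, given $(\xi,\xi')$, the words $w_{[0,N)}$ and $w'_{[0,N)}$ have laws $\rho^N_\xi$ and $\rho^N_{\xi'}$.

**Step 2: alignment on long intervals.** Let $k$ be independent and uniform in $[0,N)$, and put $j=\lfloor k/n\rfloor$. Define
$$\theta_n(B)=\mathbb P\big(T^kx\in B,\ Z_j(x)=Y_j\ \big|\ Y,k\big).$$
Then $\mathbb E\theta_n\le\mu$ and $\mathbb E\theta_n(X)\ge a$. The measure $\mathbb E[\theta_n\otimes\theta_n]$ is the law of $(T^kx,T^kx')$ restricted to the event $Z_j(x)=Z_j(x')=Y_j$. On that event the two orbits are $\varepsilon$-close throughout $[jn,(j+1)n)$. As in Lemma 3, a weak limit $\lambda$ is therefore concentrated on $\Gamma_\varepsilon$.

Fix $0<\delta\le\varepsilon/2$. By Lemma 2, $c_0=\lambda(\Gamma_\delta)>0$. For each fixed $\ell$, the set $\{d_\ell<2\delta\}$ is open and contains $\Gamma_\delta$. We can therefore choose $\ell=\ell_n\to\infty$ so slowly that $\ell=o(N)$ and, for large $n$,
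$$\mathbb P\big(d_\ell(T^kx,T^kx')<2\delta\big)\ge c_0/2.$$

Let $J$ be the union of all intervals $[i,i+\ell)\subset[0,N)$ with $d_\ell(T^ix,T^ix')<2\delta$. Then $\mathbb E|J|/N\ge c_0/2-o(1)$. Moreover, $J$ has at most $N/\ell$ components, so $H(J)=o(N)$.

Along a subsequence,
$$\frac1N\,\mathbb E\sum_{i\in J}\mathrm{Dirac}(T^ix,T^ix')\to c\lambda',$$
where $c>0$ and $\lambda'$ is a probability measure. Since $J$ has $o(N)$ components, $\lambda'$ is invariant and concentrated on $\Gamma_{2\delta}$. Its marginals are invariant and bounded by $\mu/c$, so they equal $\mu$.

Let $\beta$ be the image of $\lambda'$ under the pair of name maps. Lemma 1(a) gives $h(\beta)\le h$. Also
$$\beta(w_0\ne w'_0)\le\gamma(\delta):=\mu\{y:d(y,X\setminus\alpha(y))\le2\delta\}.$$
Because the boundaries are null, $\gamma(\delta)\to0$ as $\delta\to0$.

Let $w_J,w'_J$ be the words read along $J$. Let $v,v'$ be the words read along $[0,N)\setminus J$, of length $L=N-|J|$. The name maps are continuous $\lambda'$-a.e., and concatenation affects only $o(N)$ blocks of any fixed length. Hence
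$$\mathbb E\big[\tfrac{|J|}N e(w_J,w'_J)\big]\to c\beta.\tag{7}$$
Both marginals of $\beta$ are $\rho$, and $w,w'$ each have law $\rho$. Subtracting gives
$$\mathbb E\big[\tfrac LN e(v)\big]\to(1-c)\rho,\qquad \mathbb E\big[\tfrac LN e(v')\big]\to(1-c)\rho.\tag{8}$$

**Step 3: recoupling the remaining times.** Put $W=(\xi,\xi',J,w_J,w'_J)$. By (7) and Lemma 4(a),
$$H(w_J,w'_J\mid J)\le(ch+o(1))N.$$
By Step 1,
$$H(w_{[0,N)}\mid\xi,\xi')=H(w_{[0,N)}\mid\xi)\ge(h-1/n)N.$$
Therefore
$$\begin{aligned}
H(v\mid W)=H(w_{[0,N)}\mid W)
&\ge H(w_{[0,N)}\mid\xi,\xi')-H(J)-H(w_J,w'_J\mid J)\\
&\ge((1-c)h-o(1))N.
\end{aligned}$$
The same bound holds for $v'$. Let $\nu_W,\nu'_W$ be the conditional laws of $v,v'$ given $W$. By (8), Lemma 4(b) and the definition of $D$,
$$\mathbb E\big[\tfrac LN\,\bar d(\nu_W,\nu'_W)\big]\le(1-c)D+o(1).\tag{9}$$

Keep $W$, and resample $(v,v')$ from an optimal coupling of $\nu_W$ and $\nu'_W$. This preserves the laws of $(W,v)$ and $(W,v')$. Given $(\xi,\xi')$, the reassembled words thus still form a coupling of $\rho^N_\xi$ and $\rho^N_{\xi'}$.

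By (7), the expected number of mismatches in $J$ is at most $(c\gamma(\delta)+o(1))N$. Together with (6) and (9), this gives in the limit
$$D\le c\gamma(\delta)+(1-c)D.$$
Since $c>0$, we get $D\le\gamma(\delta)$. Letting $\delta\to0$ gives $D=0$. ∎

## 6. Proof of Theorem B

**The partition sum bound implies (B).** Given a cover in the definition of $\Lambda_t(\varepsilon)$, replace its members by their closures and make them disjoint. For the resulting partition $Z$, Jensen's inequality gives
$$H_\mu(Z)+t\int\varphi\,d\mu\le\sum_{U\in Z}\mu(U)\Big(\sup_US_t\varphi-\log\mu(U)\Big)\le\log\sum_{U\in Z}e^{\sup_US_t\varphi}.$$
For an equilibrium state, this yields $H_t(\varepsilon)-th\le\log\Lambda_t(\varepsilon)-tP$.

Now assume (B). Since $H_t(\varepsilon)$ is nondecreasing in $t$, (B) also holds along the multiples of any positive $c\in\mathbb T$. So the map $f_c$, with the metric $d_c$, satisfies (E) and (B).

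**The eigenvalue group is discrete.** Let $\lambda$ be given by Lemma 3 for $f_1$. By almost expansivity, $\lambda$-a.e. pair has the form $(x,f_tx)$.

Suppose there is a sequence of nonzero eigenfrequencies $a\to0$. Choose eigenfunctions with $|u_a|=1$ and $u_a(f_tx)=e^{iat}u_a(x)$ for all $t$ and all $x$ in an invariant conull set. They are $\Pi$-measurable. Put
$$B_a=\{(x,y):|u_a(x)-u_a(y)|\le|a|^{1/2}\}.$$
Since $|u_a(x)-u_a(f_tx)|\le|at|$, we have $\lambda(B_a)\to1$. The law of $u_a$ is invariant under rotation by $a$, so $(\mu\otimes\mu)(B_a)=O(|a|^{1/2})$. This contradicts the absolute continuity in Lemma 3.

**Conclusion.** If the eigenvalue group is trivial, then $f_1$ is weakly mixing. Theorem A and (T1) finish the proof.

Otherwise the group is generated by the frequency $2\pi/c$ for some positive $c\in\mathbb T$. The corresponding eigenfunction defines a factor map $\vartheta:X\to\mathbb T/c\mathbb Z$. Disintegrate $\mu=\int\mu_\vartheta\,d\vartheta$. For a.e. $\vartheta$, the system is isomorphic to the suspension, or tower, of constant height $c$ over $(X,\mu_\vartheta,f_c)$.

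This base is ergodic, has entropy $ch$, and satisfies (E). It is weakly mixing, because an eigenvalue $e^{ia}$ of the base gives the eigenfrequency $a/c$ of the suspension, which forces $a\in2\pi\mathbb Z$.

For infinitely many $n$, take a partition $Z^{(n)}$ of $d_{nc}$-diameter at most $\varepsilon$ with $H_\mu(Z^{(n)})\le nch+C$. The functions
$$\vartheta\mapsto H_{\mu_\vartheta}(Z^{(n)})-nch$$
are nonnegative by Lemma 1(b), and have integrals at most $C$ by concavity. By Fatou's lemma, almost every $\mu_\vartheta$ satisfies (B). Theorem A shows that the base is Bernoulli.

By (T1), the base is the time-$c$ map of a Bernoulli action $(g_t)$. The map $(y,t)\mapsto(g_ty,\ t\bmod c)$ identifies its suspension with the product of $(g_t)$ and the rotation. ∎

## 7. Proof of Theorem C

An ergodic almost expansive equilibrium state has finite entropy, so we may assume $P<\infty$. By Theorem B, it suffices to show $\Lambda_t(\varepsilon)\le Ce^{tP}$. This is the counting argument of [CT, §4]. We include it to show that it needs only the stated hypotheses. Constants $C$ are independent of $t$ and may change from line to line.

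Choose $\zeta\in\mathbb T$ with $1/\zeta\in\mathbb N$ such that $d(f_uz,z)\le\delta$ for all $z$ and all $u\in\mathbb T$ with $|u|<\zeta$. For maps take $\zeta=1$. Then $d_{t'}\le d_t+2\delta$ whenever $t\le t'<t+\zeta$.

**Good segments.** Let $E_t$ be a maximal $(t,4\delta)$-separated subset of $\bigcup_{t\le t'<t+\zeta}\mathcal G_{t'}$. We claim that
$$\sum_{z\in E_t}e^{S_t\varphi(z)}\le Ce^{tP}.\tag{10}$$
For $t<t_0$ this follows from compactness.

For $t\ge t_0$, glue the segments corresponding to a tuple $(z_1,\dots,z_k)\in E_t^k$ using hypothesis 1. We obtain a point $y$ and starting times $a_j$ with $a_{j+1}-a_j\in[t,t+\tau+1]$. The sequence $(\lfloor a_j/\zeta\rfloor)_j$ takes at most $C^k$ values.

Put $R=k(t+\tau+1)$. Distinct tuples with the same rounded sequence give points with
$$d_R(y,y')>4\delta-2\delta-\delta=\delta.$$
By hypothesis 2, $S_R\varphi(y)\ge\sum_jS_t\varphi(z_j)-Ck$. So the $k$-th power of the sum in (10) is at most $C^k$ times the sum of $e^{S_R\varphi}$ over some $(R,\delta)$-separated set. Such sums grow at exponential rate at most $P$. Taking $k$-th roots and letting $k\to\infty$ proves (10).

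**All segments.** By hypothesis 3, there is $\eta>0$ with
$$\Lambda(\mathcal D^c\cup[\mathcal P]\cup[\mathcal S],\delta,\varepsilon,t)\le Ce^{t(P-\eta)}\quad\text{for all }t.\tag{11}$$

Let $(x,t)\in\mathcal D$ have decomposition $p,g,s$. Put $i=\lfloor p\rfloor$ and $j=\lfloor s\rfloor$. Round $p,g$ down to multiples $p',g'$ of $\zeta$. Label $x$ by $i,j,p',g'$ and the following data.

- If $i>0$, a point within $d_i$-distance $\delta$ of $x$, in a fixed maximal $(i,\delta)$-separated subset of $[\mathcal P]_i$.
- If $j>0$, the analogous point for $f_{t-j}x\in[\mathcal S]_j$.
- A point $z\in E_{g'}$ with $d_{g'}(f_px,z)\le4\delta$, and hence $d_{g'}(f_{p'}x,z)\le5\delta$.
- Sets containing $f_ix$ and $f_{p'+g'}x$, from a fixed finite cover of $X$ of $d_3$-diameter at most $\delta$.

The last item controls the intervals $[i,p']$ and $[p'+g',t-j]$, which have length at most 3. Points with the same label are therefore within $d_t$-distance $10\delta\le\varepsilon$.

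Over the whole good segment starting at $z$, the orbit of $f_{p'}x$ stays within $7\delta<\varepsilon$ of the orbit of $z$. Hypothesis 2 thus gives $S_{g'}\varphi(f_{p'}x)\le S_{g'}\varphi(z)+C$.

For given $i,j$ there are boundedly many pairs $p',g'$, and $|g'-(t-i-j)|\le4$. By (10) and (11), the label classes have total weight at most
$$C\sum_{i,j\ge0}e^{(i+j)(P-\eta)}e^{(t-i-j)P}\le Ce^{tP}.$$

Finally, cover $(\mathcal D^c)_t$ by the closed $d_t$-balls of radius $\delta$ around a maximal separated subset. By (11), their total weight is also at most $Ce^{tP}$. ∎

## 8. Proof of Corollary D

**(1)** Apply Theorem C with every segment in $\mathcal G$. The measure is K by [Le], so there is no period.

**(2)** Let $G$ be the group and $X$ the quotient of the space of geodesic lines in $Y$. We use the following known results.

- The flow has a unique measure of maximal entropy $\mu$, and $h$ is the critical exponent of $G$ [Ri2].
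- Almost every geodesic bounds no flat strip, and $\mu$ is mixing outside the stated tree case [Ri1].
- The orbit growth satisfies $\#\{g\in G:d(o,go)\le R\}\le Ce^{hR}$ [Ya].

Give $X$ the quotient of the metric $\int d(\gamma(u),\gamma'(u))e^{-2|u|}du$. By convexity, this integral is at least $d(\gamma(0),\gamma'(0))$. Choose $\varepsilon>0$ with $2\varepsilon$ less than the minimal displacement of the nontrivial elements of $G$.

If two orbits stay $\varepsilon$-close, the group element realizing their distance is unique at each time, and hence constant in time. The orbits therefore have parallel lifts. By the flat strip theorem, $\mu$ is almost expansive at scale $\varepsilon$.

Choose $R$, independent of $t$, so that geodesics that are $\varepsilon/2$-close on $[-R,t+R]$ have $d_t$-distance at most $\varepsilon$. Choose a finite set $F\subset Y$ such that $GF$ is $\varepsilon/4$-dense. Every element of $X$ has a lift $\gamma$ with $\gamma(-R)$ within $\varepsilon/4$ of some $p\in F$ and $\gamma(t+R)$ within $\varepsilon/4$ of some $q\in GF$.

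At most $Ce^{ht}$ pairs $(p,q)$ occur. By convexity, lifts with the same pair are $\varepsilon/2$-close on $[-R,t+R]$. Thus $\Lambda_t(\varepsilon)\le Ce^{ht}$ for $\varphi=0$. Theorem B applies, and mixing excludes a period.

**(3)** By [CKW], the unique measure of maximal entropy $\mu$ is mixing. Their proof of uniqueness verifies the hypotheses of [CT] on a finite cover, with $\varphi=0$ and every segment good. By Theorem C, the measure of maximal entropy $\hat\mu$ on that cover is Bernoulli up to a period. It projects to $\mu$, because finite covers preserve entropy.

For some $c>0$, almost every ergodic component of $\hat\mu$ under $f_c$ is Bernoulli. Since $\mu$ is ergodic for $f_c$, almost every such component projects onto $\mu$. So $(f_c,\mu)$ is a factor of a Bernoulli system, and (T1) completes the proof. ∎
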